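\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\induce}[2]{#1\langle #2 \rangle}
\newenvironment{subproof}{\par\noindent {\it Proof}.\ }{\hfill$\lozenge$\par\vspace{11pt}}

\title{Arc-disjoint in- and out-branchings in 3-arc-strong digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every 3-arc-strong digraph contains an out-branching and an in-branching with no common arc, for any choice of the two roots. This settles a conjecture of Thomassen from 1989 with the smallest possible constant. More generally, arc-connectivity $p+q+\max\{p,q\}$ guarantees $p$ out-branchings and $q$ in-branchings which are pairwise arc-disjoint and have prescribed roots. Hence every $3k$-arc-strong digraph has $k$ arc-disjoint strong spanning subdigraphs, and the case $k=2$ proves a conjecture of Bang-Jensen and Yeo. It also follows that a weighted digraph whose dicuts all have weight at least $\tau$ has a packing of $\lfloor\tau/3\rfloor$ dijoins. We end with some open problems.\\
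\noindent{\bf Keywords:} Arc-disjoint branchings, good pair, arc-connectivity, strong arc decomposition, dijoin.
\end{abstract}

\section{Introduction}

In an undirected graph, edge-connectivity $2k$ forces $k$ edge-disjoint spanning trees, as Nash-Williams \cite{NW} and Tutte \cite{Tutte} showed. In a digraph one may ask for spanning trees directed away from a root, called {\bf out-branchings}, or towards a root, called {\bf in-branchings}. When all the trees are of the same kind, the packing problem is solved by a theorem of Edmonds \cite{Edmonds}, of which Lov\'asz \cite{Lovasz} found a short constructive proof.

The situation changes when both kinds are required. Following \cite{BBHY}, we call an in-branching and an out-branching with no common arc a {\bf good pair}. Thomassen proved that the existence of a good pair with a given common root is NP-complete to decide (see \cite{BJ91}), and he proposed the following sufficient condition.

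\begin{conjecture}[Thomassen~\cite{Thomassen}]\label{conj:T}
For some integer $C$, every $C$-arc-strong digraph has a good pair with any prescribed roots.
\end{conjecture}

A strong digraph contains branchings of both kinds at every root, so the next conjecture is stronger.

\begin{conjecture}[Bang-Jensen and Yeo~\cite{BY}]\label{conj:BY}
For some integer $K$, every $K$-arc-strong digraph has two arc-disjoint strong spanning subdigraphs.
\end{conjecture}

Both conjectures are known for semicomplete digraphs \cite{BJ91,BY}, locally semicomplete digraphs \cite{BH}, semicomplete compositions \cite{BGY} and split digraphs \cite{BW}. Recently Zhou, Bang-Jensen and Gao \cite{ZBG} obtained packings of strong spanning subdigraphs in large digraphs where each vertex has a bounded number of non-neighbours. The starting point of the present paper is the following result.

\begin{theorem}[Bang-Jensen, Bessy, Havet and Yeo~\cite{BBHY}]\label{thm:BBHY}
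A 2-arc-strong digraph without parallel arcs has a good pair if its independence number is at most 2.
\end{theorem}

The roots cannot be prescribed here. The same authors conjectured that they can be if the digraph is 3-arc-strong and has independence number 2. They also exhibited a 2-arc-strong digraph on 10 vertices with no good pair at all, and Gu, Gutin, Li, Shi and Taoqiu \cite{Gu} showed that there is no smaller one. We prove that arc-connectivity 3 is enough, with no assumption on the independence number.

\begin{theorem}\label{thm:three}
Let $D$ be a 3-arc-strong digraph and let $s,t\in V(D)$. Then $D$ has an out-branching rooted at $s$ and an in-branching rooted at $t$ which are arc-disjoint. They can be found in polynomial time.
\end{theorem}

Thus Conjecture~\ref{conj:T} holds with $C=3$, and the example on 10 vertices shows that this value is optimal. The existence statement is the case $p=q=1$ of our second result.

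\begin{theorem}\label{thm:many}
Let $D$ be a digraph with arc-connectivity at least $p+q+\max\{p,q\}$, and let $s_1,\dots,s_p,t_1,\dots,t_q$ be vertices, not necessarily distinct. Then $D$ has out-branchings rooted at $s_1,\dots,s_p$ and in-branchings rooted at $t_1,\dots,t_q$ such that all $p+q$ branchings are pairwise arc-disjoint.
\end{theorem}

In particular Conjecture~\ref{conj:BY} holds with $K=6$. We do not know whether 6 is optimal.

In both proofs the trees are grown one path at a time. A new path may leave some cuts with one arc too few, but it can be chosen so that all these cuts have a vertex in common. The next path then connects this vertex to another tree, which repairs all of them at once. Section~\ref{sec:three} carries this out for two trees, using the uncrossing method of Lov\'asz \cite{Lovasz}. For more trees we need a lemma on removable paths which extends a theorem of Mader \cite{Mader}. It is proved in Section~\ref{sec:path} and applied in Section~\ref{sec:many}.

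\section{Notation and preliminaries}

We use the terminology of \cite{BG}. Digraphs are finite and loopless, and parallel arcs are allowed. Paths are directed and may consist of a single vertex. An {\bf out-tree} ({\bf in-tree}) is an oriented tree with all arcs directed away from (towards) its root; it need not be spanning.

Let $G$ be a digraph and $S$ a set of vertices. We write $d^-_G(S)$ and $d^+_G(S)$ for the numbers of arcs of $G$ entering and leaving $S$. The digraph is {\bf $k$-arc-strong} if $d^+_G(S)\ge k$ for every non-empty proper subset $S$ of $V(G)$, and its {\bf arc-connectivity} is the largest such $k$. The subdigraph induced by $S$ is $\induce{G}{S}$. If $H$ is a subdigraph, then $G\setminus H$ is obtained by deleting the arcs of $H$ and keeping all vertices.

For a statement $\mathcal S$, we put $[\mathcal S]=1$ if $\mathcal S$ is true and $[\mathcal S]=0$ otherwise. Every path $P$ from $a$ to $b$ satisfies
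\begin{equation}\label{eq:leave}
d^+_P(S)\ge [a\in S]-[b\in S].
\end{equation}

A {\bf demand} on a set $W$ is an integer-valued function $f$ on the non-empty subsets of $W$ such that
\[
f(X)\ge f(Y)\ \text{ if } X\subseteq Y,\qquad
f(X)+f(Y)\le f(X\cap Y)+f(X\cup Y)\ \text{ if } X\cap Y\ne\emptyset .
\]
For a fixed set $B$ and a fixed vertex $w$, the functions $S\mapsto[S\cap B=\emptyset]$ and $S\mapsto-[w\in S]$ are demands. So is every sum of demands.

\begin{lemma}\label{lem:uncross}
Let $G$ be a digraph, let $f^-,f^+$ be demands on $W\subseteq V(G)$, and put $\sigma^-=d^-_G-f^-$ and $\sigma^+=d^+_G-f^+$. Let $X,Y\subseteq W$.
\begin{itemize}
\item[(i)] If $X\cap Y\neq\emptyset$, then $\sigma^\varepsilon(X)+\sigma^\varepsilon(Y)\ge\sigma^\varepsilon(X\cap Y)+\sigma^\varepsilon(X\cup Y)$ for $\varepsilon\in\{-,+\}$.
\item[(ii)] If $X-Y$ and $Y-X$ are non-empty, then $\sigma^-(X)+\sigma^+(Y)\ge\sigma^-(X-Y)+\sigma^+(Y-X)+m$, where $m$ is the number of arcs with one end in $X\cap Y$ and the other outside $X\cup Y$.
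\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from the submodularity of $d^-_G$ and $d^+_G$. For (ii), comparing the contributions of each arc gives
\[
d^-_G(X)+d^+_G(Y)=d^-_G(X-Y)+d^+_G(Y-X)+m .
\]
Moreover $f^-(X-Y)\ge f^-(X)$ and $f^+(Y-X)\ge f^+(Y)$.
\end{proof}

\section{Good pairs in 3-arc-strong digraphs}\label{sec:three}

In this section $D=(V,A)$ is 3-arc-strong, and $I$ and $O$ are an in-tree and an out-tree of $D$ with no common arc. We put $R=V(I)$, $B=V(O)$ and $U=D\setminus(I\cup O)$.

\begin{lemma}\label{lem:oneside}
Let $v\in V-R$. Suppose that $d^-_U(S)\ge2$ for every non-empty $S\subseteq V-B$, and that $d^+_U(S)\ge1$ for every $S\subseteq V-R$ containing $v$. Then $U$ has a path $P$ from $v$ to a vertex $u$ such that $V(P)\cap R=\{u\}$ and
\[
d^-_{U\setminus P}(S)\ge 2-[u\in S]\qquad\text{for every non-empty }S\subseteq V-B .
\]
\end{lemma}
\begin{proof}
We grow an out-tree $F$ of $U$ from $v$, one arc at a time, until it meets $R$. Write $X=V(F)$ and $d=d^-_{U\setminus F}$. Together with $F$ we maintain a set $Z$ with the following properties.
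\begin{itemize}
\item[(a)] $Z$ meets $R$ and contains the vertex most recently added to $F$.
\item[(b)] Either $Z=V$, or $Z\subseteq V-B$ and $d(Z)=1$.
\item[(c)] $d(S)\ge 2-[Z\subseteq S]$ for every non-empty $S\subseteq V-B$.
\end{itemize}
Initially $X=\{v\}$ and $Z=V$. When $F$ first meets $R$, in a vertex $u$ say, we have $u\in Z$. By (c), the path from $v$ to $u$ in $F$ is then as required. So assume that $X\cap R=\emptyset$; we show how to extend $F$.

A {\bf candidate} is an arc of $U$ from $Z\cap X$ to $Z-X$. There is at least one. If $Z=V$, this follows from $d^+_U(X)\ge1$. Otherwise $Z-X$ is a non-empty proper subset of $Z$ by (a), and so $d(Z-X)\ge2>d(Z)$.

A set $S\subseteq V-B$ {\bf blocks} a candidate $e$ if $e$ enters $S$ and $d(S)=2$. Note that a set entered by $e$ does not contain $Z$, since it misses the tail of $e$. If $S$ and $S'$ block $e$, then $d(S\cup S')\ge2$, and so $S\cap S'$ blocks $e$ by submodularity and (c). If $S$ blocks $e$ and $Z\ne V$, then
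\[
d(S\cap Z)\le d(S)+d(Z)-d(S\cup Z)\le2,
\]
so $S\cap Z$ blocks $e$ too. Hence a blocked candidate $e$ has a unique minimal blocking set $Z_e$, and $Z_e\subseteq Z$.

\medskip
{\bf Case 1:} {\em Some candidate $e$ is not blocked.} Add $e$ to $F$ and keep $Z$. Every subset $S$ of $V-B$ entered by $e$ had $d(S)\ge3$, and $e$ does not enter $Z$. Thus (a)--(c) still hold.

\medskip
{\bf Case 2:} {\em Some candidate $e$ is blocked and $Z_e$ meets $R$.} Add $e$ to $F$ and replace $Z$ by $Z_e$. Then (a) and (b) hold. The only values of $d$ that drop below 2 in this step are those of the sets blocking $e$. They drop to 1, and these sets contain $Z_e$. The sets that already had value 1 contain the old $Z$, and hence $Z_e$. So (c) holds.

\medskip
It remains to show that one of the two cases occurs. Suppose not, and choose a candidate $e$ with $|Z_e|$ minimum. The set $Z_e-X$ is non-empty and disjoint from $R\cup B\cup X$. Hence every arc of $D$ entering it belongs to $U\setminus F$, and $d(Z_e-X)\ge3>d(Z_e)$. Therefore $U$ has an arc $e'=xy$ from $Z_e\cap X$ to $Z_e-X$, and $e'$ is a candidate.

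The set $Z_e\cup Z_{e'}$ misses $R$, so it does not contain $Z$, and $d(Z_e\cup Z_{e'})\ge2$. By submodularity and (c), the set $Z_e\cap Z_{e'}$ blocks $e'$. Thus $Z_{e'}\subseteq Z_e-\{x\}$, contradicting the choice of $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Start with $V(O)=\{s\}$ and $V(I)=\{t\}$. Consider the conditions
\begin{align}
d^-_U(S)&\ge2\qquad\text{for every non-empty }S\subseteq V-B,\label{eq:in}\\
d^+_U(S)&\ge2\qquad\text{for every non-empty }S\subseteq V-R.\label{eq:out}
\end{align}
We maintain the following invariant: one of them holds, and the other holds except that the sets containing one particular vertex may have degree 1. This is true initially.

Suppose that $I$ and $O$ are not both spanning. Reversing all arcs exchanges the roles of the two trees and of the two conditions. If one condition fails, we may therefore assume that it is \eqref{eq:out}, and we let $v\notin R$ be the exceptional vertex. If neither fails, we may assume that $R\ne V$, and we take any $v\notin R$. Apply Lemma~\ref{lem:oneside} and add the resulting path $P$ to $I$.

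A set disjoint from the enlarged in-tree does not contain $v$, and no arc of $P$ leaves it. So \eqref{eq:out} now holds without exception. By the lemma, \eqref{eq:in} holds except that sets containing the last vertex of $P$ may have in-degree 1. The invariant is preserved and $|R|+|B|$ has increased, so after fewer than $2|V|$ rounds both trees are spanning.

Each round adds fewer than $|V|$ arcs to $F$. One maximum flow computation decides whether a candidate $e$ is blocked and, if so, finds $Z_e$. Hence the procedure runs in polynomial time.
\end{proof}

\section{Removable paths}\label{sec:path}

With several trees of each kind, a new path has to respect lower bounds on both in-degrees and out-degrees. Mader \cite{Mader} proved that any two vertices $x,y$ of a $k$-arc-strong digraph are joined by an $(x,y)$-path whose arcs can be deleted so that the digraph remains $(k-1)$-arc-strong. The next lemma extends this to general demands. Mader's theorem is recovered by letting $W$ be the whole vertex set, $B=\{x\}$ and $f^\pm(S)=(k-1)[x\notin S]$, and adding an arc from $b=y$ to a new vertex $c$.

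\begin{lemma}\label{lem:path}
Let $G$ be a digraph, let $B\subseteq W\subseteq V(G)$, and let $f^-,f^+$ be demands on $W$. Let $bc$ be an arc with $b\in W$ and $c\notin W$ such that $b$ is reachable from $B$ in $\induce{G}{W}$. Suppose that every non-empty $S\subseteq W$ satisfies
\[
d^-_G(S)\ge f^-(S)+[S\cap B=\emptyset]\qquad\text{and}\qquad d^+_G(S)\ge f^+(S)+[S\cap B=\emptyset].
\]
Then $\induce{G}{W}+bc$ has a path $P$ from a vertex $w$ to $c$ such that $V(P)\cap B=\{w\}$ and every non-empty $S\subseteq W$ satisfies
\[
d^-_{G\setminus P}(S)\ge f^-(S)\qquad\text{and}\qquad d^+_{G\setminus P}(S)\ge f^+(S)-[w\in S].
\]
\end{lemma}
\begin{proof}
We use induction on $|W|$. Put $G'=\induce{G}{W}+bc$, and call a path of $G'$ starting in $B$ a {\bf $B$-path}. Unless stated otherwise, sets are non-empty subsets of $W$. For a $B$-path $P$ from $w$ to $x$, define
\[
\sigma^-_P(S)=d^-_{G\setminus P}(S)-f^-(S),\qquad
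\sigma^+_P(S)=d^+_{G\setminus P}(S)-f^+(S)+[w\in S].
\]
Lemma~\ref{lem:uncross} applies to this pair of functions. By hypothesis,
\begin{equation}\label{eq:untouched}
\sigma^-_P(S)\ge1\ \text{ and }\ \sigma^+_P(S)\ge1\qquad\text{if $S$ is disjoint from }B\cup V(P).
\end{equation}
We say that $P$ is {\bf open} if $\sigma^-_P(S)\ge0$ and $\sigma^+_P(S)\ge[x\in S]$ for every set $S$. A $B$-path with no arcs is open.

For $a\in B\cup V(P)$, let $P_a$ be the initial segment of $P$ ending in $a$ if $a\in V(P)$, and the path consisting of $a$ alone otherwise. Then
\begin{equation}\label{eq:retract}
\sigma^-_{P_a}(S)\ge\sigma^-_P(S),\qquad
\sigma^+_{P_a}(S)\ge\sigma^+_P(S)+[a\in S]-[x\in S].
\end{equation}
The first inequality is clear. The second follows from \eqref{eq:leave}, applied to the segment of $P$ from $a$ to $x$ if $a\in V(P)$, and to the whole of $P$ otherwise. In particular, initial segments of open paths are open.

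It suffices to find an open path ending in $c$. Such a path satisfies the two required inequalities, and by \eqref{eq:leave} so does the segment starting at its last vertex in $B$. Suppose for a contradiction that no open path ends in $c$.

A {\bf barrier} of an open path $P$ ending in $x$ is a set $S$ such that $x\notin S$ and at least one of $\sigma^-_P(S),\sigma^+_P(S)$ is zero. A vertex is {\bf covered} if it lies on an open path or in a barrier of an open path. All vertices of $B$ are covered and $c$ is not. As $c$ is reachable from $B$ in $G'$, there is an arc $yz$ of $G'$ such that $y$ is covered and $z$ is not.

\begin{claim}\label{cl:cover}
There is no $B$-path $P'$ ending in $z$ such that $\sigma^-_{P'}(S)\ge0$ and $\sigma^+_{P'}(S)\ge0$ for all sets $S$ not containing $z$.
\end{claim}
\begin{subproof}
Suppose that $P'$ is such a path, and let $P$ be its longest open initial segment. Since $z$ is not covered, $P\ne P'$. Let $x$ be the end of $P$ and let $xx'$ be the next arc of $P'$. Some set $S$ violates the definition of an open path for $P+xx'$.

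If $\sigma^-_{P+xx'}(S)<0$, then $xx'$ enters $S$ and $\sigma^-_P(S)=0$. If $\sigma^+_{P+xx'}(S)<[x'\in S]$, then comparison with $\sigma^+_P(S)\ge[x\in S]$ shows that $x\notin S$, $x'\in S$ and $\sigma^+_P(S)=0$. In both cases $S$ is a barrier of $P$ and is entered by $xx'$.

As $z$ is not covered, $z\notin S$. So the part of $P'$ after $P$ both enters and leaves $S$. Hence $\sigma^-_{P'}(S)\le\sigma^-_P(S)-1$ and $\sigma^+_{P'}(S)\le\sigma^+_P(S)-1$. One of these values is negative, a contradiction.
\end{subproof}

If $y$ were the end of an open path $P$, then $z\notin V(P)$ and $P+yz$ would contradict Claim~\ref{cl:cover}. Hence $y$ lies in a barrier $T$ of some open path $P$, say from $w$ to $x$. Since $z$ is not covered, $z\notin T\cup V(P)$, and so $yz$ is an arc of $G\setminus P$ leaving $T$. Also $|T|<|W|$, because $x\in W-T$. Write $\sigma^\pm=\sigma^\pm_P$ and $B'=T\cap(B\cup V(P))$. By \eqref{eq:untouched}, $B'\neq\emptyset$.

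\begin{claim}\label{cl:reach}
The vertex $y$ is reachable from $B'$ in $\induce{(G\setminus P)}{T}$.
\end{claim}
\begin{subproof}
Suppose first that $\sigma^-(T)=0$, and let $J$ be the set of vertices that reach $y$ in this digraph. Every arc of $G\setminus P$ entering $J$ enters $T$, and $f^-(J)\ge f^-(T)$. So $\sigma^-(J)\le0$, and $J$ meets $B'$ by \eqref{eq:untouched}.

Suppose now that $\sigma^+(T)=0$, and let $J$ be the set of vertices reachable from $B'$ in this digraph. Every arc of $G\setminus P$ leaving $J$ leaves $T$. If $y\notin J$, then $yz$ leaves $T$ but not $J$. As $S\mapsto f^+(S)-[w\in S]$ is a demand, this gives $\sigma^+(J)\le\sigma^+(T)-1<0$, which is impossible.
\end{subproof}

Apply the induction hypothesis to the digraph $G\setminus P$, the sets $B'\subseteq T$, the arc $yz$, and the demands $f^-(S)$ and $f^+(S)-[w\in S]$ on $T$. Its assumptions hold by Claim~\ref{cl:reach}, by \eqref{eq:untouched}, and because $P$ is open. We obtain a path $Q$ in $\induce{(G\setminus P)}{T}+yz$ from a vertex $a$ to $z$ such that $V(Q)\cap B'=\{a\}$ and
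\begin{equation}\label{eq:inner}
d^-_Q(S)\le\sigma^-(S),\qquad d^+_Q(S)\le\sigma^+(S)+[a\in S]\qquad\text{for all non-empty }S\subseteq T.
\end{equation}

\begin{claim}\label{cl:extend}
Every set $S$ not containing $z$ satisfies
\[
d^-_Q(S)\le\sigma^-(S)\qquad\text{and}\qquad d^+_Q(S)\le\sigma^+(S)+[a\in S]-[x\in S].
\]
\end{claim}
\begin{subproof}
Recall that $\sigma^-(S)\ge0$ and $\sigma^+(S)\ge[x\in S]$. If $S\cap T=\emptyset$, then $Q$ avoids $S$ and we are done. If $T\subseteq S$, then $d^-_Q(S)=0$ and $d^+_Q(S)=1=[a\in S]$. If $S\subseteq T$, then $x\notin S$ and \eqref{eq:inner} applies.

So assume that $S\cap T$, $S-T$ and $T-S$ are all non-empty, and put $\delta=[y\in S]$. If $\delta=1$, then $yz$ goes from $S\cap T$ to a vertex outside $S\cup T$. Hence $m\ge\delta$ when Lemma~\ref{lem:uncross}(ii) is applied to $S$ and $T$, in either order. All vertices of $Q$ except $z$ lie in $T$, and therefore
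\[
d^\pm_Q(S)=d^\pm_Q(S\cap T),\qquad
d^-_Q(T-S)=d^+_Q(S)-\delta,\qquad
d^+_Q(T-S)=d^-_Q(S)+1-\delta .
\]
Also $[x\in S]=[x\in S-T]=[x\in S\cup T]$, since $x\notin T$. We now combine Lemma~\ref{lem:uncross} with \eqref{eq:inner}.

{\bf Case A.} $\sigma^-(T)=0$. Then
\begin{align*}
\sigma^-(S)&\ge\sigma^-(S\cap T)+\sigma^-(S\cup T)\ge d^-_Q(S),\\
\sigma^+(S)&\ge\sigma^-(T-S)+\sigma^+(S-T)+\delta\ge d^-_Q(T-S)+[x\in S]+\delta=d^+_Q(S)+[x\in S].
\end{align*}

{\bf Case B.} $\sigma^+(T)=0$. Then
\begin{align*}
\sigma^-(S)&\ge\sigma^-(S-T)+\sigma^+(T-S)+\delta\ge d^+_Q(T-S)-1+\delta=d^-_Q(S),\\
\sigma^+(S)&\ge\sigma^+(S\cap T)+\sigma^+(S\cup T)\ge d^+_Q(S)-[a\in S]+[x\in S].
\end{align*}
The claim follows in both cases.
\end{subproof}

The paths $P_a$ and $Q$ have only the vertex $a$ in common, so their concatenation $P'$ is a $B$-path ending in $z$. We have $\sigma^\pm_{P'}=\sigma^\pm_{P_a}-d^\pm_Q$. By \eqref{eq:retract} and Claim~\ref{cl:extend}, both functions are non-negative on all sets not containing $z$. This contradicts Claim~\ref{cl:cover}.
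\end{proof}

\section{Packing branchings, strong subdigraphs and dijoins}\label{sec:many}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $V=V(D)$. We grow $p$ out-trees and $q$ in-trees, pairwise arc-disjoint, each starting as its prescribed root. Let $U$ be the spanning subdigraph of $D$ formed by the arcs in none of the trees. For a non-empty $S\subseteq V$, let $o(S)$ and $i(S)$ be the numbers of out-trees and of in-trees having no vertex in $S$. Define the demands
\[
g^-(S)=2o(S)+i(S),\qquad g^+(S)=o(S)+2i(S).
\]
We maintain the following invariant. There are a vertex $u$ and a sign $\varepsilon$ such that, for all non-empty $S\subseteq V$,
\begin{equation}\label{eq:inv}
d^\varepsilon_U(S)\ge g^\varepsilon(S)-[u\in S]\qquad\text{and}\qquad d^{-\varepsilon}_U(S)\ge g^{-\varepsilon}(S).
\end{equation}
This holds initially, since $g^\pm(V)=0$ and $g^\pm(S)\le p+q+\max\{p,q\}$ for every $S$.

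Suppose that some tree is not spanning. Call $S$ {\bf deficient} if $d^\varepsilon_U(S)=g^\varepsilon(S)-1$. We first choose a tree $F$ with $u\notin V(F)$ that is disjoint from all deficient sets. If there are no deficient sets, let $F$ be any non-spanning tree and redefine $u$ to be a vertex outside $F$. Otherwise all deficient sets contain $u$, so by Lemma~\ref{lem:uncross}(i) and \eqref{eq:inv} their union $X$ is deficient. Then $g^\varepsilon(X)\ge1$, so some tree $F$ is disjoint from $X$.

Reversing all arcs exchanges out-trees with in-trees and $g^-$ with $g^+$. Hence we may assume that $F$ is an out-tree, while $\varepsilon$ may be either sign. Put $B=V(F)$, and let $f^-,f^+$ be defined as $g^-,g^+$ but with $F$ left out of the count. These are non-negative demands, and
\[
g^-(S)=f^-(S)+2[S\cap B=\emptyset],\qquad g^+(S)=f^+(S)+[S\cap B=\emptyset].
\]
Since deficient sets contain $u$ and are disjoint from $B$, we get for either value of $\varepsilon$ that
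\begin{equation}\label{eq:hyp}
d^-_U(S)\ge f^-(S)+[S\cap B=\emptyset],\qquad
d^+_U(S)+[u\in S]\ge f^+(S)+[S\cap B=\emptyset].
\end{equation}
The set of vertices that reach $u$ in $U$ has in-degree zero, so it meets $B$ by the first inequality.

Let $G$ be obtained from $U$ by adding a new vertex $c$ and the arc $uc$. By \eqref{eq:hyp}, Lemma~\ref{lem:path} applies to $G$ with $W=V$ and $b=u$. After dropping the last arc $uc$, we obtain a path $P$ in $U$ from a vertex $w$ to $u$ such that $V(P)\cap B=\{w\}$ and, for all non-empty $S\subseteq V$,
\begin{equation}\label{eq:after}
d^-_{U\setminus P}(S)\ge f^-(S),\qquad d^+_{U\setminus P}(S)\ge f^+(S)-[w\in S].
\end{equation}

Add $P$ to $F$. We check \eqref{eq:inv} with the vertex $w$ and the sign $+$. If $S$ meets the enlarged tree, then the new values of $g^\pm(S)$ are $f^\pm(S)$, and \eqref{eq:after} is what we need. If $S$ does not meet it, then $u\notin S$, so $S$ was not deficient. Moreover its degrees and demands have not changed. Thus the invariant is preserved. As $F$ has gained the vertex $u$, the process ends with all trees spanning.
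\end{proof}

\begin{corollary}\label{cor:strong}
Every $3k$-arc-strong digraph has $k$ pairwise arc-disjoint strong spanning subdigraphs. In particular, Conjecture~\ref{conj:BY} holds with $K=6$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:many} with $p=q=k$ and all roots equal. The union of the $j$th out-branching and the $j$th in-branching is strong and spanning, for each $j$.
\end{proof}

A {\bf dicut} is the set of arcs leaving a non-empty proper vertex set that no arc enters, and a {\bf dijoin} is a set of arcs meeting every dicut. Woodall \cite{Woodall} conjectured that there are $\tau$ disjoint dijoins whenever every dicut has at least $\tau$ arcs. Cornu\'ejols, Liu and Ravi \cite{CLR} proved that there are $\lfloor\tau/6\rfloor$. The weighted form of the conjecture, due to Edmonds and Giles, was refuted by Schrijver \cite{Schrijver}. It does hold up to a factor 3.

\begin{corollary}\label{cor:dijoin}
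Let the arcs of a digraph $D$ have non-negative integer weights, and suppose that every dicut has weight at least the positive integer $\tau$. Then $D$ has $\lfloor\tau/3\rfloor$ dijoins, not necessarily distinct, such that the number of them containing any given arc is at most the weight of that arc.
\end{corollary}
\begin{proof}
Form $D'$ by replacing each arc $xy$ of weight $h$ by $h$ copies of $xy$ and $\tau$ arcs from $y$ to $x$. Let $S$ be a non-empty proper vertex set. If an arc of $D$ enters $S$, then $d^+_{D'}(S)\ge\tau$. Otherwise the arcs of $D'$ leaving $S$ are exactly the copies of the arcs of a dicut, and again $d^+_{D'}(S)\ge\tau$.

By Corollary~\ref{cor:strong}, $D'$ has $\lfloor\tau/3\rfloor$ arc-disjoint strong spanning subdigraphs. Each of them contains a copy of an arc of every dicut of $D$. For each subdigraph, take the arcs of $D$ of which it contains a copy.
\end{proof}

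\section{Remarks and open problems}

For prescribed roots, the constant in Theorem~\ref{thm:three} cannot be lowered even for digraphs of independence number 2, as the digraph $W$ of \cite{BBHY} shows. For unprescribed roots, Theorem~\ref{thm:BBHY} shows that arc-connectivity 2 suffices when the independence number is at most 2. The example on 10 vertices has independence number 4, so from that value on the threshold is exactly 3. The only undecided case is the following question from \cite{BBHY}.

\begin{problem}
Is there a good pair in every 2-arc-strong digraph with independence number 3?
\end{problem}

The same example and Corollary~\ref{cor:strong} show that the least constant in Conjecture~\ref{conj:BY} lies between 3 and 6.

\begin{problem}
Does every 3-arc-strong digraph have two arc-disjoint strong spanning subdigraphs?
\end{problem}

Arc-connectivity $p+q$ is necessary for the conclusion of Theorem~\ref{thm:many} to hold for all choices of roots, and for $p=q=1$ it is not sufficient.

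\begin{problem}
Does Theorem~\ref{thm:many} remain true for arc-connectivity $p+q+1$?
\end{problem}

The recursion in the proof of Lemma~\ref{lem:path} may branch, and we have no polynomial bound on its running time.

\begin{problem}
Can the branchings of Theorem~\ref{thm:many} be found in polynomial time for all $p$ and $q$?
\end{problem}

\end{document}
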